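\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}_2}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\QQ}{\mathbf{Q}}
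\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Bounded interpolation of automorphic periods]{Bounded $p$-adic interpolation of automorphic periods for $\GL$ at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F67; Secondary 11F41, 11F33, 11R23, 22E50}

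\begin{abstract}
We construct bounded $p$-adic interpolation series for toric periods of Hilbert modular forms of parallel weight two, and so for self-dual Rankin-Selberg central values, in ring class towers at any prime $\pp$ of a totally real field. Nothing is assumed about the local component of the form at $\pp$, the local field, or the splitting of $\pp$ in the CM extension. The single measure of the ordinary theory is replaced by finitely many measures. They are defined over the whole completed Hecke algebra, and are combined by multipliers which depend neither on the CM field nor on the character away from $\pp$. At nonsplit primes we deduce a nonvanishing theorem which is uniform in the $\pp$-parts of the conductors of both the form and the character. For root number $-1$, we interpolate CM points by finitely many Iwasawa cohomology classes.
\end{abstract}

\maketitle

\section{Introduction}

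Fix a totally real field $F$, a prime $\pp$ of $F$ above $p$, and embeddings of $\ov\QQ$ into $\mathbf C$ and $\ov\QQ_p$. Let $K$ be a CM extension of $F$, with quadratic character $\eta$. Throughout, $\pi$ is a cuspidal automorphic representation of $\GL(\mathbf A_F)$ of parallel weight two and trivial central character, and $\Omega$ is a ring class character, that is, an idele class character of $K$ of finite order which is trivial on $\mathbf A_F^\times$. We write $\epsilon(1/2,\pi\times\Omega)=(-1)^k$ with $k\in\{0,1\}$.

Extending the construction of Bertolini-Darmon \cite{BD}, Van Order \cite{VO} interpolates the values $L^{(k)}(1/2,\pi\times\Omega)$, for $\Omega$ of $\pp$-power conductor, by a measure. She works under the following conditions.

\begin{hypothesis}\label{hyp}
The representation $\pi$ is ordinary at $\pp$. Its conductor is $\pp^\delta\NN^+\NN^-$, where $\delta\le1$, the ideal $\NN^+$ is a product of primes split in $K$, and $\NN^-$ is a squarefree product of inert primes. If $\delta=1$, then $\pp$ splits in $K$.
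\end{hypothesis}

Our purpose is to dispense with Hypothesis \ref{hyp} altogether. The supersingular theory over $\QQ$ suggests what to look for. There one has two measures instead of one, and the periods are recovered from them using multipliers which do not depend on $K$ (see \cite{DI}, \cite{BBL}). We show that finitely many measures always suffice, and that the same ones serve for all $\pi$ of a given level away from $\pp$.

We begin with the case $k=0$. Let $B$ be a totally definite quaternion algebra over $F$, possibly ramified at $\pp$, and let $\GG=B^\times/F^\times$. Fix a compact open subgroup $U\subset\GG(\wh F^{\pp})$ and a quadratic \'etale subalgebra $\KK\subset B_\pp$, and put $T=\KK^\times/F_\pp^\times$.

\begin{definition}
A \emph{CM datum} $(K,g,\cc)$ consists of a CM extension $K\subset B$ of $F$, an element $g\in\GG(\wh F)$ with $g_\pp^{-1}K_\pp g_\pp=\KK$, and an ideal $\cc\subset\OO_F$ prime to $\pp$ such that the prime-to-$\pp$ part of $\wh\OO_\cc^\times$ maps into $gUg^{-1}$. Here $\OO_\cc=\OO_F+\cc\OO_K$. We attach to it the profinite group
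\[ X=\varprojlim_n\Pic(\OO_{\cc\pp^n})/\Pic(\OO_F). \]
Conjugation by $g_\pp$ gives a map $T\to X$, with open image and discrete kernel. We write $\Omega_\pp$ for the pullback to $T$ of a character $\Omega$ of $X$.
\end{definition}

Consider all $\pi$ having a Jacquet-Langlands transfer $\pi'$ to $\GG$ with $(\pi')^U\ne0$. We take vectors $\varphi\in(\pi')^U$ to be $\ov\QQ$-valued functions on $\GG(F)\backslash\GG(\wh F)/U$, and define their periods by
\[ P_\Omega(g\varphi)=\int_X\varphi(\sigma g)\Omega(\sigma)\,d\sigma,\qquad \operatorname{vol}(X)=1. \]
Let $\TT$ be the completed Hecke algebra of level $U$ (see \S\ref{homology}). Each such $\pi$ defines a homomorphism $\TT\to\ov\ZZ_p$. Thus $\Theta\in\TT[[X]]$ specializes to a bounded measure $\Theta(\pi)$ on $X$, whose value at $\Omega$ we denote by $\Theta(\pi,\Omega)$. Let $*$ be the involution induced by inversion on $X$, and let $\ba$ be the product of local toric integrals recalled in \S\ref{formulae}.

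\begin{theorem}\label{main}
Fix $B$, $U$ and $\KK$. There exist a compact open subgroup $T_0\subset T$, an integer $r$, and multipliers $c_1(\varphi,\omega),\dots,c_r(\varphi,\omega)\in\ov\QQ_p$, defined for all vectors $\varphi$ as above and all finite order characters $\omega$ of $T$, with the following property. For every CM datum there are $\Theta_1,\dots,\Theta_r\in\TT[[X]]$ such that
\begin{equation}\label{period}
\sum_{i=1}^r c_i(\varphi,\Omega_\pp)\,\Theta_i(\pi,\Omega)=[X:T_0]\cdot P_\Omega(g\varphi)
\end{equation}
for all $\pi$, all $\varphi\in(\pi')^U$, and all finite order characters $\Omega$ of $X$. For decomposable $\varphi_1,\varphi_2$, the elements $\mathfrak L_{ij}=\Theta_i\Theta_j^*\in\TT[[X]]$ therefore satisfy
\begin{multline}\label{interp}
\sum_{i,j}c_i(\varphi_1,\Omega_\pp)\,c_j(\varphi_2,\Omega_\pp^{-1})\,\mathfrak L_{ij}(\pi,\Omega)\\
=[X:T_0]^2\cdot\frac{\zeta_F(2)L(1/2,\pi\times\Omega)}{8L(1,\eta)^2L(1,\pi,\ad)}\cdot\ba(g\varphi_1,g\varphi_2).
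\end{multline}
If $B$ splits at $\pp$ and $\pi\not\cong\pi\otimes\eta$, then the measures $\Theta_i(\pi)$ are not all zero.
\end{theorem}

Every pair $(\pi,\Omega)$ with $k=0$ appears in \eqref{interp} with $\ba\neq0$ for some choice of the data. In particular $\pi_\pp$ may be supercuspidal of any depth, $F_\pp$ is arbitrary, $p$ may be $2$, and the residual Galois representation may be reducible.

The order of the quantifiers is the point of the theorem. For one CM datum taken alone, \eqref{period} would say nothing. But $r$ and the multipliers are fixed before $K$ and $\cc$ are chosen, and $[X:T_0]$ is unbounded. It follows, for instance, that the periods along any $r+1$ twists of a tower by characters trivial at $\pp$ are linearly dependent over the Iwasawa algebra (Corollary \ref{dependence}). In finite slope we obtain a decomposition of the usual unbounded distribution into bounded measures, and for ordinary $\pi$ this recovers the measure of \cite{VO} (Corollary \ref{slope}).

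When $\pp$ does not split, nontriviality holds in a much stronger form.

\begin{theorem}\label{nonvanishing}
Fix an ideal $\NN$ prime to $\pp$, and suppose that $\pp$ does not split in $K$. There is an ideal $\cc$ prime to $\pp$ with the following property. For every $\pi$ of conductor dividing $\NN\pp^\infty$, and every $\Omega$ of $\pp$-power conductor with $\epsilon(1/2,\pi\times\Omega)=+1$, there is a ring class character $\chi$ of conductor dividing $\cc$, with $\chi_\pp=1$, such that
\[ L(1/2,\pi\times\Omega\chi)\neq0. \]
For all but finitely many such $K$, one can take $\cc=\OO_F$.
\end{theorem}

The characters $\chi$ range over a fixed finite set, while the conductors of $\pi$ and $\Omega$ are unbounded, and no pair $(\pi,\Omega)$ is excluded.

We turn to the case $k=1$. Let $B$ now be split at exactly one real place, and define $U$, $\KK$ and CM data as before. Let $A/F$ be a simple abelian variety parametrized by the Shimura curves for $\GG$ of level $U$ away from $\pp$, and let $\pi_A$ be the associated representation of \cite{YZZ}. After an isogeny, $\End(A)$ is the ring of integers of a number field, which we embed in $\ov\QQ$. Let $\OO\subset\ov\QQ_p$ be its completion, and $\mathbf T_A$ the corresponding factor of the Tate module. For $\varphi\in\pi_A^U$, the period $P_\Omega(g\varphi)$ is now an average of CM points. It has a Kummer class in $H^1(K,\mathbf T_A\otimes_\OO\ov\QQ_p(\Omega))$, and its height computes $L'(1/2,\pi_A\times\Omega)$ by Theorem \ref{formula}.

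\begin{theorem}\label{main1}
Fix $B$, $U$, $\KK$ and $A$, with no condition on the reduction of $A$ at $\pp$. There exist an integer $r$ and multipliers $c_i(\varphi,\omega)\in\ov\QQ_p$ with the following property. For every CM datum there are classes $\kappa_1,\dots,\kappa_r\in H^1(K,\mathbf T_A\otimes_\OO\OO[[X]])$ and a non-zero-divisor $\Delta\in\OO[[X]]$ such that, for all $\varphi\in\pi_A^U$ and all finite order characters $\Omega$ of $X$,
\[ \sum_{i=1}^rc_i(\varphi,\Omega_\pp)\,\kappa_i(\Omega)=\Delta(\Omega)\cdot\operatorname{Kum}\big(P_\Omega(g\varphi)\big). \]
\end{theorem}

Let us compare these results with earlier work. For ordinary forms, the conditions on level and weight have been relaxed by Chida-Hsieh \cite{CH}, Hung \cite{Hu} and Bergunde-Gehrmann \cite{BG}, and Longo-Vigni \cite{LV1} treat Hida families. In finite slope there are unbounded distributions, see e.g.\ Kim \cite{Ki}. Bounded signed measures and classes, modelled on those of Pollack, Kobayashi and Sprung, are known at primes of good reduction over $\QQ$ by \cite{DI}, \cite{BBL}, \cite{LV2}, \cite{CaW}; see also \cite{VO1} for Hilbert modular forms with $a_\pp=0$. These constructions all start from the distribution relations given by a Hecke operator at $\pp$. We know of no earlier construction covering supercuspidal $\pi_\pp$ in general, or all non-ordinary $\pi_\pp$ when $F_\pp\ne\QQ_p$, or the whole of $\TT$.

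We view a torus orbit as a functional on completed cohomology, as Emerton \cite{Em} and Colmez-Wang \cite{CoW} do with the modular symbol $\{0,\infty\}$ over $\QQ$. In place of the $p$-adic local Langlands correspondence, we prove a finiteness theorem for restriction to an arbitrary maximal torus (Theorem \ref{finite}). For single representations, such finiteness was known for principal series and for $\GL(\QQ_p)$, by work of Morra and Chen-Wang (see \cite{ChW}). For a ramified torus and $p>2$ it is due to Zhao \cite{Zh}, building on Sorgdrager \cite{So}. The idea of transferring Casimir relations to characteristic $p$ by using many radii at once is Sorgdrager's, and Lemma \ref{basis} is a variant of a lemma which he takes from Schneider-Teitelbaum \cite{ST} and extends. The Casimir relations come from Dospinescu-Pa\v sk\=unas-Schraen \cite{DPS} and Pa\v sk\=unas-Quast \cite{PQ}. What we add is a limiting argument in the ring of Fargues-Fontaine, which handles all tori and all $p$, and a descent argument for the split torus. The passage from equidistribution to nonvanishing of class group twists of one fixed form is due to Michel-Venkatesh \cite{MV1}.

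\begin{remark}
One would like to express the multipliers through the dual exponential map of the local Galois representation at $\pp$, as in Perrin-Riou's conjectures. We do not prove this. Our multipliers are defined through the integral structure of $\pi'$. They are explicit finite sums of values of $\varphi$ when $\KK$ is a field, and are not explicit when $\KK$ is split. We also do not determine the least possible $r$, and the $\Theta_i$ are non-unique coordinates of the element \eqref{theta}.
\end{remark}

\noindent\textbf{Outline of article.} In \S2 we recall the central value formulae and prove the Casimir relations on completed homology. The local finiteness theorem occupies \S3. The constructions for $k=0$ and $k=1$ are carried out in \S4.

\subsection{Notations}\label{notations}
Put $E=F_\pp$, $d=[E:\QQ_p]$ and $G=B_\pp^\times/E^\times$. Let $G^+$ be the image in $G$ of the elements of reduced norm one. The Lie algebra $\fg$ of $G$ consists of the elements of $B_\pp$ of trace zero. Write $\fg=\ft\oplus\KK\mathsf j$, where $\ft=\fg\cap\KK$, $\mathsf j^2\in E^\times$, and $\mathsf jy=\bar y\mathsf j$ for $y\in\KK$. If $\KK$ is split, we take it to be the diagonal in $\operatorname M_2(E)$, so that $\KK\mathsf j=\fn\oplus\bar\fn$ is the sum of the upper and lower nilpotent subalgebras.

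Let $\fh\subset\fg$ be a direct sum of $\OO_E$-lattices in these summands, multiplied by a large power of $p$. Put $H_n=\exp(p^n\fh)$ and $T_n=\exp(p^n\fh\cap\ft)$. Then $H=H_0\subset G^+$ is a uniform pro-$p$ group, and $\exp$ induces group isomorphisms $p^n\fh/p^{2n}\fh\cong H_n/H_{2n}$. If $\KK$ is split, define $N_n$ and $\ov N_n$ likewise from $\fn$ and $\bar\fn$ for all $n\in\ZZ$, and put $t=\operatorname{diag}(p,1)$. Then $H_n=N_nT_n\ov N_n$, the group $T_0$ normalizes each factor, and
\[ tN_nt^{-1}=N_{n+1},\qquad t\ov N_nt^{-1}=\ov N_{n-1}. \]
If $\KK$ is a field, put $t=1$. In both cases $\Lambda_T=\ZZ_p[[T_0\times t^{\wh\ZZ}]]$.

Let $\Lambda=\ZZ_p[[H]]$, let $\xi_1,\dots,\xi_{3d}$ be a $\ZZ_p$-basis of $\fh$, and put $b_i=\exp(\xi_i)-1\in\Lambda$. We use the following facts from \cite[\S4]{ST}. The ordered monomials $b^{\mathbf j}$ form a topological basis of $\Lambda$. For $0\le s\le1/2$, the function
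\[ \val_s\Big(\sum c_{\mathbf j}b^{\mathbf j}\Big)=\inf\big(\ord_p c_{\mathbf j}+s|\mathbf j|\big) \]
is a \emph{pseudo-valuation}, meaning that $p^{-\val_s}$ is a submultiplicative ultrametric seminorm. For $s>0$, the completion $D_s$ of $\Lambda[1/p]$ contains the enveloping algebra of $\fg$ over $\QQ_p$, via $\xi=\log\exp\xi$ for $\xi\in\fh$. For rational $s$ it is noetherian and flat over $\Lambda$. The limit $\varprojlim_{s\to0}D_s$ is the algebra of locally analytic distributions on $H$.

For a finite field $\FF$ of characteristic $p$, let $\fa$ be the augmentation ideal of $\FF[[H]]$. Its graded ring is the polynomial ring in the $b_i$. Hence the ideal $\fa_n$ generated by $H_n-1$ satisfies
\begin{equation}\label{ideals}
\fa^{3dp^n}\subset\fa_n\subset\fa^{p^n}.
\end{equation}
Finally, let $(\xi_i^*)$ be the basis dual to $(\xi_i)$ for the form $\Tr_{E/\QQ_p}\trd(\xi\xi')$. For $a\in E$ we have the Casimir element $C_a=\sum_i(a\xi_i)\cdot\xi_i^*\in D_s$.

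\section{Central value formulae and completed homology}

\subsection{Central values and central derivatives}\label{formulae}
We normalize measures and invariant pairings as in \cite[Ch.~1]{YZZ}. For decomposable vectors, put
\[ \ba(\varphi_1,\varphi_2)=\prod_v\frac{L(1,\eta_v)L(1,\pi_v,\ad)}{\zeta_{F_v}(2)L(1/2,\pi_v\times\Omega_v)}\int_{K_v^\times/F_v^\times}(h\varphi_{1,v},\varphi_{2,v})_v\,\Omega_v(h)\,dh. \]

\begin{theorem}[{Waldspurger, Yuan-Zhang-Zhang; \cite[Theorems 1.2 and 1.4]{YZZ}}]\label{formula}
In the cases $k=0$ and $k=1$ respectively,
\begin{align*}
P_\Omega(\varphi_1)P_{\Omega^{-1}}(\varphi_2)&=\frac{\zeta_F(2)L(1/2,\pi\times\Omega)}{8L(1,\eta)^2L(1,\pi,\ad)}\,\ba(\varphi_1,\varphi_2),\\
\langle P_\Omega(\varphi_1),P_{\Omega^{-1}}(\varphi_2)\rangle&=\frac{\zeta_F(2)L'(1/2,\pi_A\times\Omega)}{4L(1,\eta)^2L(1,\pi_A,\ad)}\,\ba(\varphi_1,\varphi_2).
\end{align*}
In the second line $\varphi_2\in\pi_{A^\vee}$, and the pairing is the $\End(A)$-linear N\'eron-Tate pairing.
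\end{theorem}

By the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, a pair $(\pi,\Omega)$ with $k=0$ determines a unique quaternion algebra $B\supset K$ for which $\ba$ is not identically zero on $\pi'$. It is totally definite, and it is split wherever $\pi$ is unramified.

\subsection{Completed homology}\label{homology}

\begin{definition}
Let $O=W(\FF)$ for a finite field $\FF$, and let $S=O[[x_1,\dots,x_e]]$ with $e\ge0$. Let $M$ be a compact $p$-torsion-free $S$-module with a continuous $S$-linear right action of $G$, finitely generated over $\Lambda$. We call $M$ a \emph{Casimir module} if for each $a\in E$ there is a power series $\chi_a$ over $O[1/p]$, convergent on the open unit polydisc, such that $C_a=\chi_a(x)$ on $M\otimes_\Lambda D_s$ for all rational $s\in(0,1/2]$.
\end{definition}

The series does converge in operator norm on the Banach module $M\otimes_\Lambda D_s$. Indeed, $S$ acts with norm at most $1$, and some power of each $x_i$ sends $M$ into $M\cdot(p,b_1,\dots,b_{3d})$, so has norm at most $p^{-s}$. By flatness, a closed $S[G]$-submodule of a Casimir module is a Casimir module.

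Let $Y_n$ be the finite set $\GG(F)\backslash\GG(\wh F)/UH_n$ if $k=0$, and the Riemann surface $\GG(F)\backslash\mathfrak H^\pm\times\GG(\wh F)/UH_n$ if $k=1$. Since $H$ is torsion-free, $Y_n\to Y_0$ is an unramified Galois cover with group $H/H_n$. Put
\[ Y=\varprojlim Y_n,\qquad \widetilde H_j=\varprojlim H_j(Y_n,\ZZ_p),\qquad M=\widetilde H_k. \]
Then $M$ is $p$-torsion-free and finitely generated over $\Lambda$. If $k=0$, it is the module of measures on $Y$, and is free over $\Lambda$.

Let $\TT$ be the inverse limit of the $\ZZ_p$-algebras generated on $H_k(Y_n,\ZZ_p)$ by the Hecke operators $\mathsf T_\fl$, for the primes $\fl\nmid p$ at which $B$ is split and $U$ is hyperspecial. The Galois representations of the eigenforms glue to a continuous two-dimensional determinant over $\TT$, with traces of Frobenius $\mathsf T_\fl$. As is standard, $\TT$ is then a finite product of complete noetherian local rings $\TT_\mm$, each a quotient of a pseudodeformation ring \cite{Ch}. For each $\mm$ we fix a surjection $S\to\TT_\mm$, with $\FF=\TT/\mm$.

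Let $Z$ be the finite group $F_+^\times\backslash\wh F^\times/\wh F^{\times2}\nrd(U)$. If $k=1$, it is the set of components of every $Y_n$. If $k=0$ and $B$ splits at $\pp$, it is $Y/G^+$, by strong approximation. Fix a prime $\fl$ as above whose class in $Z$ is trivial, and put
\[ \nu=\mathsf T_\fl-\mathbf N\fl-1. \]
This operator kills $\ZZ[Z]$. Its eigenvalue $\nu(\pi)$ on a cuspidal $\pi$ is nonzero, since $\pi_\fl$ is not the trivial representation.

\begin{proposition}\label{casimir}
For each $\mm$ there are series $\chi_a$ as above, vanishing at the points of parallel weight two, such that $\nu^{2k}(C_a-\chi_a(x))$ kills every $M_\mm\otimes_\Lambda D_s$. In particular, $M_\mm$ is a Casimir module if $k=0$.
\end{proposition}

\begin{proof}
We follow the method of \cite{DPS}. By \cite[Theorem 1.1]{PQ}, a continuous two-dimensional determinant of $\operatorname{Gal}(\ov E/E)$ over a rigid space $\mathcal X$ has a Sen polynomial. This is a monic quadratic polynomial over $E\otimes_{\QQ_p}\OO(\mathcal X)$ which specializes at each point to the Sen polynomial of the corresponding semisimple representation. Take $\mathcal X=(\operatorname{Spf}\TT_\mm)^{\rm rig}$, and let $\mathfrak d$ be the discriminant of this polynomial. Since $\mathcal X$ is closed in the open polydisc, which is a Stein space, the function $\frac12\Tr_{E/\QQ_p}(a(\mathfrak d-1))$ lifts to a series $\chi_a$.

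For a finitely generated $\ZZ_p[[H_n]]$-module $L$, there is a Hecke-equivariant spectral sequence
\begin{equation}\label{ss}
\Ext^i_{\ZZ_p[[H_n]]}(\widetilde H_j,L)\Longrightarrow H^{i+j}(Y_n,L).
\end{equation}
First let $L$ be a lattice in the irreducible algebraic representation $W$ of highest weights $(k_\iota-2)$, indexed by the embeddings $\iota:E\to\ov\QQ_p$. We have $H^1(H_n,W)=H^2(H_n,W)=0$ by the theorems of Lazard and Whitehead. Hence $\Hom_{H_n}(M,W)=H^k(Y_n,W)$. Over $\ov\QQ_p$, this space is spanned by classical Hecke eigenvectors, whose Galois representations have Hodge-Tate weights at $\iota$ differing by $k_\iota-1$ (see \cite{Sk}; this is clear for Eisenstein eigenvectors). On $W$, the element $C_a$ acts by $\frac12\sum_\iota\iota(a)((k_\iota-1)^2-1)$. So $C_a-\chi_a(x)$ kills every locally algebraic functional on $M_\mm$.

Next, $\nu^{2k}$ factors through a $\Lambda$-linear map $\psi$ from $M$ to a finite free module. This is clear if $k=0$. If $k=1$, then $\nu$ kills $\widetilde H_0=\ZZ_p[Z]$. It also kills $H^2(Y_0,L)$ for every $L$, since this group is either zero or, by Poincar\'e duality, $\widetilde H_0\otimes_\Lambda L$. By \eqref{ss}, $\nu^2$ kills $\Ext^1_\Lambda(M,L)$. Take for $L$ the kernel of a surjection from a finite free module onto $M$.

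For $m\in M_\mm$, the coordinates of $\psi(mC_a-\chi_a(x)m)$ are compatible as $s$ varies, so they are locally analytic distributions on $H$. They kill the locally algebraic functions, which are dense in the locally analytic ones. Hence they vanish.
\end{proof}

\section{Finiteness along tori of quaternion algebras}

This section is local. Let $M$ be a Casimir module. Put $M_0=M/(p,x)M$, let $V$ be its continuous $\FF$-linear dual, and let $\ov V=V\otimes_\FF\ov\FF$. These duals are admissible smooth representations of $G$.

\subsection{A consequence of the Casimir relations}

\begin{proposition}\label{key}
For every $l\ge0$ there is $c\geq0$ such that the following holds for all sufficiently large $n$. Let $v\in\ov V$ be fixed by $H_{n+l}$ and by $T_{n-c}$.
\begin{itemize}
\item[(i)] If $\KK$ is a field, then $v$ is fixed by $H_n$.
\item[(ii)] If $\KK$ is split, then $(u-1)(\bar u-1)v=0$ for all $u\in N_n$ and $\bar u\in\ov N_n$.
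\end{itemize}
\end{proposition}

We first construct a basis of $M$ which is orthogonal for a whole interval of radii. Write $M=P/J$, with $P$ free over $S[[H]]$ on finitely many generators $\mathbf e_h$. Then $P$ is the product of the lines $O\mu$ over the monomials $\mu=\mathbf e_hx^{\mathbf i}b^{\mathbf j}$. Put $\deg_x\mu=|\mathbf i|$ and $\deg_b\mu=|\mathbf j|$. Given $\varepsilon>0$, extend $\val_s$ to $S[[H]]$ and to $P$ by giving each $x_i$ weight $\varepsilon$ and each $\mathbf e_h$ weight $0$.

\begin{lemma}\label{basis}
There are $\varepsilon>0$ with $1/\varepsilon\in\ZZ$, a number $s_0\in(0,1/2]$, and a set $\mathcal S$ of monomials such that $P=J\oplus\prod_{\mu\in\mathcal S}O\mu$, and such that projection to the second summand does not decrease $\val_s$ for any $s\in[0,s_0]$.
\end{lemma}

\begin{proof}
Order the monomials lexicographically by $(|\mathbf i|,|\mathbf j|,\mathbf i,\mathbf j,h)$. The leading monomial of a nonzero element of $P/pP$ is the least one occurring in it. Right multiplication by $x^{\mathbf i}b^{\mathbf j}$ adds $(\mathbf i,\mathbf j)$ to the exponents of the leading monomial. Let $\mathcal S$ be the complement of the set of leading monomials of the image of $J$. By Dickson's lemma, there are finitely many $y_h\in J$, with leading monomials $\mu_h$ of coefficient $1$ modulo $p$, such that every $\mu\notin\mathcal S$ is the leading monomial of some $y_\mu=y_hx^{\mathbf i}b^{\mathbf j}$.

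Choose $\varepsilon$, and then $s_0$, so small that for all $h$
\[ \varepsilon\deg_x\mu_h+s_0\deg_b\mu_h\le1,\qquad s_0\deg_b\mu_h\le\varepsilon. \]
Each term of $y_h$ either is divisible by $p$, or has larger $\deg_x$ than $\mu_h$, or has the same $\deg_x$ and no smaller $\deg_b$. So $\val_s(y_h)\ge\val_s(\mu_h)$ for $s\le s_0$, and hence $\val_s(y_\mu)\ge\val_s(\mu)$.

Define a continuous $O$-linear map $\red:P\to P$ which fixes $\mathcal S$ and sends $\mu\notin\mathcal S$ to $\mu-y_\mu$. It is the identity modulo $J$, and it decreases no $\val_s$. Consider the finite quotient of $P$ by $\prod_{\mathcal S}O\mu$ and by the elements with $\val_{s_0}$ above a given bound. There $\red$ is strictly triangular modulo $p$, hence nilpotent. So the iterates of $\red$ converge to a projection onto $\prod_{\mathcal S}O\mu$ which is the identity modulo $J$.

Finally, $M$ is $p$-torsion-free. A nonzero element of $J\cap\prod_{\mathcal S}O\mu$ could therefore be taken nonzero modulo $p$, and its leading monomial would contradict the definition of $\mathcal S$.
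\end{proof}

We identify $M$ with $\prod_{\mathcal S}O\mu$. Then $\val_s(m\lambda)\ge\val_s(m)+\val_s(\lambda)$ for $m\in M$, $\lambda\in S[[H]]$ and $0\le s\le s_0$.

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: operator norms.} For $\lambda\in\Lambda$ put
\[ w_s(\lambda)=\inf_{m\ne0}\big(\val_s(m\lambda)-\val_s(m)\big)\ge\val_s(\lambda). \]
For $s>0$, this pseudo-valuation extends to $D_s$, which acts on the completion $\wh M_s$ of $M[1/p]$. For rational $s'\in(0,s)$, the map $M\otimes_\Lambda D_{s'}\to\wh M_s$ is continuous with dense image. So $C_a=\chi_a(x)$ on $\wh M_s$. The weight $\varepsilon$ does not depend on $s$, and therefore
\begin{equation}\label{bounded}
\inf_{0<s\le s_0}w_s(C_a)>-\infty.
\end{equation}

For $\lambda\in\Lambda$, write $\mu\lambda=\sum_{\mu'}\lambda_{\mu\mu'}\mu'$ in the basis $\mathcal S$. Then $w_s(\lambda)$ is the infimum of $a_0+sa_1$ over the nonzero matrix entries, where
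\[ a_0=\ord_p\lambda_{\mu\mu'}+\varepsilon(\deg_x\mu'-\deg_x\mu)\in\varepsilon\ZZ,\qquad a_1=\deg_b\mu'-\deg_b\mu. \]
Each of these affine functions is nonnegative on $[0,s_0]$. Those with $a_0\ne0$ are therefore at least $\varepsilon/2$ on $[0,s_0/2]$. Let $\ov w(\lambda)\in[0,\infty]$ be the infimum of $a_1$ over the entries with $a_0=0$. Then
\begin{equation}\label{compare}
\min(s\ov w(\lambda),\varepsilon/2)\le w_s(\lambda)\le s\ov w(\lambda)\qquad(0<s\le s_0/2).
\end{equation}
So $\ov w=\lim_{s\to0}w_s/s$ is a pseudo-valuation. It factors through $\FF_p[[H]]$, and is at least $i$ on $\fa^i$. Only the entries with $a_0=0$ and $\deg_x\mu=\deg_x\mu'=0$ contribute to the action on $M_0$. Hence $\ov w(\lambda)\ge i$ implies $M_0\lambda\subset M_0\fa^i$. By \eqref{ideals},
\begin{equation}\label{kills}
\ov w(\lambda)\ge3dp^n\quad\Longrightarrow\quad\lambda\cdot\ov V^{H_n}=0.
\end{equation}

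\emph{Step 2: a commutative limit.} Let $\RR=\ZZ_p[\fg]$ be the group ring of the abstract additive group $\fg$. The ring $\ov\RR=\RR/p\RR$ is perfect, so the $p$-adic completion of $\RR$ is the Witt ring $W(\ov\RR)$. For $f=\sum c_\xi[\xi]\in\RR$ and large $n$, put $f^{(n)}=\sum c_\xi\exp(p^n\xi)\in\Lambda$. For $\rho>0$, define
\[ \mathsf w_\rho(f)=\liminf_n w_{\rho/p^n}(f^{(n)}),\qquad \ov{\mathsf w}(f)=\liminf_np^{-n}\ov w(f^{(n)}). \]
If $h\in H_m$, then $h$ is a $p^m$-th power in $H$, and the binomial theorem gives
\begin{equation}\label{binomial}
\val_s(h-1)\ge\min_{0\le i\le m}(m-i+sp^i),\qquad\ov w(h-1)\ge p^m.
\end{equation}
Now $\exp(p^n\xi)\exp(p^n\xi')$ and $\exp(p^n(\xi+\xi'))$ differ by an element of $H_{2n-O(1)}$. By \eqref{binomial}, both $w_{\rho/p^n}$ and $p^{-n}\ov w$ tend to infinity on $(ff')^{(n)}-f^{(n)}f'^{(n)}$. Thus $\mathsf w_\rho$ and $\ov{\mathsf w}$ are nonnegative pseudo-valuations on $\RR$ and $\ov\RR$ respectively. In characteristic $p$ we have $(f^p)^{(n)}=f^{(n+1)}$, so
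\[ \ov{\mathsf w}(f^p)=p\,\ov{\mathsf w}(f). \]

Since $\mathsf w_\rho(pf)=1+\mathsf w_\rho(f)$, we can extend $\mathsf w_\rho$ to $W(\ov\RR)[1/p]$ by continuity. By \eqref{compare}, we have $\min(\rho\ov{\mathsf w},\varepsilon/2)\le\mathsf w_\rho\le\rho\ov{\mathsf w}$ on $W(\ov\RR)$. The Teichm\"uller lift $\langle f\rangle$ of $f\in\ov\RR$ is the $p^j$-th power of $\langle f^{1/p^j}\rangle$. So for all $j$,
\[ \min(\rho\ov{\mathsf w}(f),p^j\varepsilon/2)\le\mathsf w_\rho(\langle f\rangle)\le\rho\ov{\mathsf w}(f), \]
and hence $\mathsf w_\rho(\langle f\rangle)=\rho\ov{\mathsf w}(f)$. Let $\Phi=\sum_{i\gg-\infty}p^i\langle f_i\rangle$. For all but countably many $\rho$, the finite numbers among the $i+\rho\ov{\mathsf w}(f_i)$ are distinct. For such $\rho$, the ultrametric inequality gives
\begin{equation}\label{gauss}
\mathsf w_\rho(\Phi)=\min_i\big(i+\rho\ov{\mathsf w}(f_i)\big).
\end{equation}

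\emph{Step 3: the Casimir elements vanish in the limit.} Put
\[ L_j(\xi)=-\sum_{i=1}^j\frac{(1-[\xi])^i}{i},\qquad\Phi_{a,j}=\sum_iL_j(a\xi_i)L_j(\xi_i^*)\in\RR[1/p]. \]
Fix $\rho$ and $\xi$. By \eqref{binomial}, $\val_{\rho/p^n}(\exp(p^n\xi)-1)$ has a positive lower bound independent of $n$. So $L_j(\xi)^{(n)}$ is bounded, and tends to $p^n\xi$ as $j\to\infty$, uniformly in $n$ for $\val_{\rho/p^n}$. Hence $\sum_iL_j(a\xi_i)^{(n)}L_j(\xi_i^*)^{(n)}$ tends uniformly to $p^{2n}C_a$. By \eqref{bounded}, $w_{\rho/p^n}(p^{2n}C_a)\to\infty$ with $n$. Therefore $\mathsf w_\rho(\Phi_{a,j})\to\infty$ as $j\to\infty$. We now fix a $\rho$ for which \eqref{gauss} holds for all $\Phi_{a,j}$, with $a$ in a $\QQ_p$-basis of $E$.

\emph{Step 4: the spectrum.} Let $C$ be a complete algebraically closed nonarchimedean field of characteristic $p$, with valuation $v_C$. Let $\BB$ be the completion of $W(\OO_C)[1/p,1/\langle\varpi\rangle]$, for a pseudo-uniformizer $\varpi$, with respect to all the Gauss valuations $\sum p^i\langle z_i\rangle\mapsto\min(i+\rho'v_C(z_i))$, $\rho'>0$. We use three facts from \cite[Ch.~1 and 4]{FF}.
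\begin{itemize}
\item Each Gauss valuation is finite on the nonzero elements of $\BB$.
\item The map $z\mapsto\log\langle z\rangle$ is a $\QQ_p$-linear injection from $1+\mm_C$ to the subspace of $\BB$ on which Frobenius acts by $p$.
\item For a finite extension $L/\QQ_p$, the ring $L\otimes_{\QQ_p}\BB$ is a finite product of domains, permuted transitively by Frobenius. So a nonzero element on which Frobenius acts by $p$ is not a zero-divisor.
\end{itemize}

Let $I\subset\ov\RR$ be the ideal generated by the $[\zeta]-1$ with $\zeta\in\ft$. Let $z:\ov\RR/I\to\OO_C$ be a homomorphism with $v_C(z(f))\ge\ov{\mathsf w}(f)$ for all $f$. We have $\ov{\mathsf w}([\xi]-1)\ge p^m$ for $\xi\in p^m\fh$ and $m\in\ZZ$. So $\xi\mapsto z([\xi])$ is a continuous homomorphism $\fg\to1+\mm_C$, and $\ell(\xi)=\log\langle z([\xi])\rangle$ is $\QQ_p$-linear. Write $\ell(\xi)=\Tr_{E/\QQ_p}\trd(\xi\phi)$ with $\phi\in\fg\otimes_{\QQ_p}\BB$.

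The element $[\xi]$ is a Teichm\"uller lift, so the images of the $\Phi_{a,j}$ in $\BB$ converge to
\[ \sum_i\ell(a\xi_i)\ell(\xi_i^*)=\Tr_{E/\QQ_p}\big(a\trd(\phi^2)\big). \]
By \eqref{gauss} and Step 3, this limit has infinite Gauss valuation at $\rho$. Hence $\trd(\phi^2)=0$.

Since $\ell$ kills $\ft$, we have $\phi=y\mathsf j$ with $y\in\KK\otimes_{\QQ_p}\BB$. Then $y\bar y=0$, and Frobenius acts on $y$ by $p$. If $\KK$ is a field, it follows that $y=0$, so $\ell=0$. If $\KK=E\times E$, one of the two coordinates of $y$ is zero, so $\ell$ kills $\fn$ or $\bar\fn$. Thus $z(f)=0$, where in the two cases respectively
\begin{equation}\label{f}
f=[\xi]-1\quad(\xi\in\fg),\qquad f=([\xi]-1)([\xi']-1)\quad(\xi\in\fn,\ \xi'\in\bar\fn).
\end{equation}

\emph{Step 5: conclusion.} Frobenius is bijective on $I$. So the quotient seminorm of $p^{-\ov{\mathsf w}}$ on $\ov\RR/I$ satisfies $\|f^p\|=\|f\|^p$, and it equals its spectral seminorm. The latter is the supremum of the bounded multiplicative seminorms \cite[Theorem 1.3.1]{Be}, and each of these comes from some $z$ as in Step 4. Hence the elements \eqref{f} have quotient seminorm zero.

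For such an $f$, we can therefore find finitely many $f_i\in\ov\RR$ and $\zeta_i\in\ft$ with
\[ \ov{\mathsf w}\Big(f-\sum f_i\cdot([\zeta_i]-1)\Big)>3dp^l. \]
Choose $c$ with all $\zeta_i\in p^{-c}\fh$. For large $n$, the element $f^{(n)}-\sum f_i^{(n)}(\exp(p^n\zeta_i)-1)$ kills $\ov V^{H_{n+l}}$, by \eqref{kills}. So $f^{(n)}v=0$ for $v$ as in the statement. Apply this with $\xi$, or $\xi$ and $\xi'$, running over $\ZZ_p$-bases of $\fh$, or of $\fh\cap\fn$ and $\fh\cap\bar\fn$. Since $H_n/H_{n+l}\cong p^n\fh/p^{n+l}\fh$ for $n\geq l$, this proves (i) and (ii).
\end{proof}

\subsection{The nonsplit case}

\begin{corollary}\label{nonsplit}
If $\KK$ is a field, then $\ov V^{T_0}\subset\ov V^{H_{m_0}}$ for some $m_0$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{key} (i) with $l=1$, and use descending induction on the level of a $T_0$-fixed vector.
\end{proof}

\subsection{The split case}
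Assume in this subsection that $\KK$ is split. For $\lambda\in\ov\FF^\times$, put $\tau=\lambda t$. We recall Mautner's observation that in any smooth representation
\begin{equation}\label{mautner}
\tau v=v\quad\Longrightarrow\quad v\text{ is fixed by }G^+.
\end{equation}
Indeed, the stabilizer of $v$ is open and normalized by $t$, so it contains all $N_n$ and $\ov N_n$.

\begin{lemma}\label{restriction}
There is $c_1$ such that restriction $H^1(H_n,\ov V)\to H^1(H_{n+c_1},\ov V)$ is zero for all $n\ge0$.
\end{lemma}

\begin{proof}
Write $M_0=P_0/J_0$ with $P_0$ finite free over $\FF[[H]]$. Then $H^1(H_n,V)$ is dual to $(J_0\cap P_0\fa_n)/J_0\fa_n$. Lifting finitely many homogeneous generators of the graded module of $J_0\subset P_0$, we find $i_0$ such that $J_0\cap P_0\fa^{i+i_0}\subset J_0\fa^i$ for all $i$. If $p^{c_1}\ge3d+i_0$, then \eqref{ideals} gives $J_0\cap P_0\fa_{n+c_1}\subset J_0\fa_n$.
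\end{proof}

\begin{proposition}\label{split}
Suppose that $V^{G^+}=0$. There is $m_0$, independent of $\lambda$, such that every $T_0$-fixed class in $\ov V/(\tau-1)\ov V$ has a representative fixed by $H_{m_0}$.
\end{proposition}

\begin{proof}
Let $v\in\ov V^{H_m}$ represent such a class. We find a representative fixed by $H_{m-1}$, provided $m$ exceeds a bound independent of $\lambda$ and $v$.

By \eqref{mautner}, $\tau-1$ is injective. So the equation $(h-1)v=(\tau-1)\beta(h)$ defines a cocycle $\beta$ on $T_0$. It vanishes on $T_m$, and since $T_0$ is abelian its values are fixed by $T_m$. For $i\geq1$ put
\[ y_i=v+\tau v+\dots+\tau^{i-1}v,\qquad y_{-i}=-(\tau^{-1}v+\dots+\tau^{-i}v). \]
Then, for all $i\ne0$ and $h\in T_0$,
\begin{equation}\label{y}
(\tau-1)y_i=\tau^iv-v,\qquad(h-1)y_i=\tau^i\beta(h)-\beta(h).
\end{equation}
For $i\gg0$, both $y_i$ and $\tau^i\beta(h)$ are fixed by $\ov N_m$, and hence so is $\beta(h)$. Taking $i\ll0$ gives the same for $N_m$. So $\beta$ takes values in $\ov V^{H_m}$.

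Put $j=c_1+3$ and $n=m-j$. Let $c$ be given by Proposition \ref{key} for $l=2j$. We take $m$ so large that the proposition applies to $n$, and that $2(n-c)\ge m+j$. The vectors $y_{\pm j}$ and $\tau^{\pm j}\beta(h)$ lie in $\ov V^{H_{m+j}}$, on which $H_{n-c}$ acts through an abelian quotient. Moreover,
\begin{equation}\label{fixed}
\tau^{-j}\beta(h)\text{ is fixed by }N_n,\qquad\tau^j\beta(h)\text{ is fixed by }\ov N_n.
\end{equation}
Define cocycles on $N_n$ and $\ov N_n$ by
\[ \beta(u)=-(u-1)y_{-j},\qquad\beta(\bar u)=-(\bar u-1)y_j. \]
We claim that our three cocycles glue to a cocycle on
\[ H_{n+1}/H_{m+j}=N_{n+1}/N_{m+j}\times T_{n+1}/T_{m+j}\times\ov N_{n+1}/\ov N_{m+j}. \]
We must check that $(g-1)\beta(g')=(g'-1)\beta(g)$ for $g,g'$ in different factors. When one of them lies in the torus, this follows from \eqref{y} and \eqref{fixed}. It remains to show that $(u-1)(\bar u-1)$ kills $y_j-y_{-j}$ for $u\in N_{n+1}$ and $\bar u\in\ov N_{n+1}$.

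Take first $u\in N_n$ and $\bar u\in\ov N_n$. By \eqref{y} and \eqref{fixed}, the vector $(u-1)(\bar u-1)(y_j-y_{-j})$ is fixed by $T_{n-c}$. It is also fixed by $H_{n+2j}$. By Proposition \ref{key} (ii), $(u-1)^2(\bar u-1)^2$ kills $y_j-y_{-j}$. Hence so does $(u-1)^p(\bar u-1)^p=(u^p-1)(\bar u^p-1)$. This proves the claim.

Since $n+1+c_1=m-2$, Lemma \ref{restriction} gives $y\in\ov V$ with $\beta(g)=-(g-1)y$ for $g\in H_{m-2}$. The vector $v'=v+(\tau-1)y$ is then fixed by $T_{m-2}$. Also $y-y_{-j}$ is fixed by $N_{m-2}$, and $y-y_j$ by $\ov N_{m-2}$. By \eqref{y},
\[ v'=\tau^{-j}v+(\tau-1)(y-y_{-j})=\tau^jv+(\tau-1)(y-y_j). \]
The first expression is fixed by $N_{m-1}$ and the second by $\ov N_{m-2}$. So $v'$ is fixed by $H_{m-1}$.
\end{proof}

\subsection{The module of toric functionals}
Let $\KK$ be arbitrary again. For a compact $\Lambda_T$-module $Q$, let $T_0$ and $t$ act diagonally on $M\wh\otimes_{\ZZ_p}Q$, and put
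\[ M_Q=(M\wh\otimes_{\ZZ_p}Q)_{T_0},\qquad\cN(M,Q)=\ker(t-1:M_Q\to M_Q). \]
These are $\Lambda_T$-modules through the action on $Q$. If $\KK$ is a field, put $M^+=M$. If $\KK$ is split, let $M^+$ be the kernel of the map from $M$ to its Hausdorff $G^+$-coinvariants. In that case $G^+$ is a perfect group, so $M^+$ has no nonzero $G^+$-coinvariants.

\begin{theorem}\label{finite}
Let $M$ be a Casimir module.
\begin{itemize}
\item[(i)] The module $\cN(M^+,\Lambda_T)$ is finitely generated over $S\wh\otimes_{\ZZ_p}\Lambda_T$.
\item[(ii)] The functor $Q\mapsto\cN(M^+,Q)$ preserves surjections. If $\KK$ is split, then $t-1$ is surjective on every $M^+_Q$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume $M=M^+$. If $\KK$ is a field, then $\cN(M,\Lambda_T)=M$ and (ii) is clear. The space $V^{T_0}$ is finite by Corollary \ref{nonsplit}, so (i) follows from the topological Nakayama lemma.

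Let $\KK$ be split. The ring $R=O[[t^{\wh\ZZ}]]$ is a product of local rings, with residue fields $\FF(\lambda)$ in which $t$ maps to $\lambda\in\ov\FF^\times$. The module $M_{\Lambda_T}=M\wh\otimes_OR$ is a product of copies of $R$. Let $\mathcal W$ be the continuous dual of $M/pM$, with scalars extended to $\ov\FF$. It is admissible, and $\mathcal W^{G^+}=0$.

The reduction of the operator $t-1$ at $\lambda$ has transpose $\tau-1$, which is injective on $\mathcal W$ by \eqref{mautner}. By Nakayama's lemma, $t-1$ is surjective on $M_{\Lambda_T}$. It is therefore surjective on $M_Q=M_{\Lambda_T}\wh\otimes_{\Lambda_T}Q$. If $Q\to Q''$ is onto with kernel $Q'$, then the kernel of $M_Q\to M_{Q''}$ is a quotient of $M_{Q'}$. The snake lemma now gives (ii).

The surjection $t-1$ on $M_{\Lambda_T}$ splits over $R$, so its kernel commutes with reduction at $\lambda$. Thus the reduction of $\cN(M,\Lambda_T)$ at $\lambda$ has dual $\mathcal Q=\mathcal W/(\tau-1)\mathcal W$, after extending scalars. The subspace $\mathcal W[x]$ killed by all $x_i$ is $\ov V$. Let $\mathcal W_1$ be the first Koszul cohomology of $x_1,\dots,x_e$ on $\mathcal W$, which is again admissible. We have an exact sequence
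\[ 0\to\ov V/(\tau-1)\ov V\to\mathcal Q[x]\to\mathcal W_1^{\tau=1}. \]
By Proposition \ref{split} and \eqref{mautner},
\[ \dim\mathcal Q[x]^{T_0}\le r:=\dim\ov V^{H_{m_0}}+\dim\mathcal W_1^{G^+}. \]
This bound is finite and independent of $\lambda$. By Nakayama's lemma, the component of $\cN(M,\Lambda_T)$ over each local factor of $S\wh\otimes\Lambda_T$ has $r$ generators. Their products over all $\lambda$ give $r$ generators of $\cN(M,\Lambda_T)$.
\end{proof}

\section{Construction of $p$-adic interpolation series}

Fix a CM datum, and put $Q=\ZZ_p[[X]]$. The group $T_0$ is compact and torsion-free, so it embeds in $X$ as an open subgroup. Hence $Q$ is finite free over $\ZZ_p[[T_0]]$, and is a quotient of a finite free $\Lambda_T$-module. For a smooth vector $\varphi$ and a finite order character $\omega$ of $T$, put
\[ \varphi_\omega=\int_{T_0}\omega(h)\,h\varphi\,dh,\qquad\operatorname{vol}(T_0)=1. \]

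\subsection{The case of $k=0$}
Here $M$ is the module of measures on $Y$. If $\KK$ is a field, we replace $\nu$ by $1$ in this subsection. In both cases $\nu M\subset M^+$.

\subsubsection{The multipliers}
By Proposition \ref{casimir} and Theorem \ref{finite}, applied to each $M_\mm$, the module $\cN(M^+,\Lambda_T)$ has finitely many generators $c_1,\dots,c_r$ over $\TT\wh\otimes\Lambda_T$. For $\varphi\in(\pi')^U$, the rule
\[ \operatorname{sp}_{\varphi,\omega}(m\otimes q)=m(\varphi_\omega)\,\omega(q) \]
is invariant under $T_0$, and so defines a functional on $\cN(M^+,\Lambda_T)$. We put
\[ c_i(\varphi,\omega)=\nu(\pi)^{-1}\operatorname{sp}_{\varphi,\omega}(c_i). \]
The CM datum plays no part in this definition.

If $\KK$ is a field, take $m_0$ as in Corollary \ref{nonsplit} for all $\mm$, and let $y_1,\dots,y_r$ represent $Y/H_{m_0}$. An element of $V^{T_0}$ vanishing at these points is zero. So the Dirac measures $\delta_{y_i}$ generate, and we may take
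\[ c_i(\varphi,\omega)=\int_{T_0}\varphi(y_ih)\,\omega(h)\,dh. \]

\subsubsection{Interpolation}

\begin{proof}[Proof of Theorem \ref{main}]
The map $X\to Y$, $\sigma\mapsto\sigma g$, is $T$-equivariant. So the element
\begin{equation}\label{theta}
\theta=\sum_{\sigma\in X/T_0}\nu\delta_{\sigma g}\otimes[\sigma]\in M^+_Q
\end{equation}
is independent of the representatives and is fixed by $t$. By Theorem \ref{finite} (ii), the images of the $c_i$ generate $\cN(M^+,Q)$ over $\TT[[X]]$. We can therefore write
\begin{equation}\label{coordinates}
\theta=\Theta_1c_1+\dots+\Theta_rc_r,\qquad\Theta_i\in\TT[[X]].
\end{equation}
Apply the functional $\operatorname{sp}_{\varphi,\Omega}(m\otimes q)=m(\varphi_{\Omega_\pp})\Omega(q)$. The left side gives
\[ \nu(\pi)\sum_{\sigma\in X/T_0}\varphi_{\Omega_\pp}(\sigma g)\Omega(\sigma)=\nu(\pi)[X:T_0]P_\Omega(g\varphi). \]
The right side gives $\nu(\pi)\sum_ic_i(\varphi,\Omega_\pp)\Theta_i(\pi,\Omega)$. This proves \eqref{period}, and \eqref{interp} follows from Theorem \ref{formula}.

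Suppose that $B$ splits at $\pp$ and that all $\Theta_i(\pi)$ are zero. Then every $\varphi\in(\pi')^U$ vanishes on $Xg$, and hence on $XgG^+$. This set is the preimage of a coset of the group of norms from $\wh K^\times$ in $Z$. By class field theory, it is either all of $Y$ or a level set of $\eta\circ\nrd$. So $\eta\circ\nrd$ is constant on the support of any nonzero $\varphi$, and $\pi\cong\pi\otimes\eta$.
\end{proof}

In the next two statements $\pi$ is fixed, and $\OO$ is the ring of integers of a sufficiently large finite extension of $\QQ_p$.

\begin{corollary}\label{dependence}
Let $\chi_0,\dots,\chi_r$ be characters of $X$ trivial on $T$. There are $f_0,\dots,f_r\in\OO[[X]]$, generating an ideal which contains a non-zero-divisor, such that $\sum_jf_j(\Omega)P_{\Omega\chi_j}(g\varphi)=0$ for all $\varphi\in(\pi')^U$ and all $\Omega$.
\end{corollary}

\begin{proof}
Twisting $(\Theta_i(\pi))_i$ by the $\chi_j$ gives $r+1$ vectors in $\OO[[X]]^r$. The total ring of fractions of $\OO[[X]]$ is a finite product of fields, and the vectors are dependent over each of them. Clear denominators and use \eqref{period}, noting that $(\Omega\chi_j)_\pp=\Omega_\pp$.
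\end{proof}

\subsubsection{Forms of finite slope}
Let $(T^n)$ be a decreasing sequence of open subgroups of $T_0$ with trivial intersection. Suppose that $\varphi_n\in(\pi')^U$ are $\OO$-valued vectors, fixed by $T^n$, such that for some $\alpha\ne0$
\[ \sum_{h\in T^n/T^{n+1}}h\varphi_{n+1}=\alpha\varphi_n. \]
The classes $x_n$ of \cite[\S4.1]{VO} provide such sequences. For example, if $\varphi$ is spherical at $\pp$ and $\alpha$ is either root of the Hecke polynomial, one takes $\varphi_n=\alpha x_n\varphi-x_{n-1}\varphi$ for large $n$. The elements $\alpha^{-n}\sum_{\sigma\in X/T^n}\varphi_n(\sigma g)[\sigma]$ define a distribution $\theta_\alpha$ on $X$.

\begin{corollary}\label{slope}
There are distributions $\log_{\alpha,i}$ on $T_0\times t^{\wh\ZZ}$, independent of the CM datum, such that $\alpha^n\log_{\alpha,i}$ is integral modulo $T^n$ for all $n$, and
\[ \nu(\pi)\,\theta_\alpha=\sum_{i=1}^r\log_{\alpha,i}\cdot\,\Theta_i(\pi). \]
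\end{corollary}

\begin{proof}
The maps $m\otimes q\mapsto\alpha^{-n}\sum_{h\in T_0/T^n}m(h\varphi_n)[h]q$, with values taken modulo $T^n$, are $T_0$-invariant and compatible as $n$ varies. Let $\log_{\alpha,i}$ be the image of $c_i$, and apply these maps to \eqref{coordinates}.
\end{proof}

If $\alpha$ is a unit, then the $\log_{\alpha,i}$ are bounded. Under Hypothesis \ref{hyp} and with $\cc=\OO_F$, the product $\theta_\alpha\theta_\alpha^*$ is then, up to a normalizing constant, the measure of \cite{VO} viewed on $X$.

\subsubsection{Nonvanishing}

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
Given $(\pi,\Omega)$, let $B$ be the algebra of Tunnell and Saito. Its finite ramified places divide $\NN\pp$. For $v\mid\NN$ the character $\Omega_v$ is unramified. So by \cite{GP}, $\pi'_v$ has a nonzero vector fixed by the units of an order which contains $\OO_{K_v}$ and whose reduced discriminant is the conductor of $\pi_v$. There are finitely many possibilities for $B$, for these conductors, and for the algebras $K_v$ with $v\mid\NN\pp$. Hence we may choose $(B,U,\KK)$ from a finite list, independent of $K$, $\pi$ and $\Omega$, so that $(\pi')^U\ne0$ and there is a CM datum $(K,g,\OO_F)$. It suffices to treat one member of the list. Take $m_0$ as in Corollary \ref{nonsplit} for all $\mm$.

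Since $T$ is compact and $\ba\ne0$, there is a nonzero $\varphi\in(\pi')^U$ on which $T$ acts by $\Omega_\pp^{-1}$. Scale it to have $p$-adic supremum norm one. Its reduction is a nonzero element of $\ov V$, for $V$ attached to the relevant $M_\mm$. It is fixed by the pro-$p$ group $T_0$, and hence by $H_{m_0}$. So there is an $H_{m_0}$-orbit in $Y$ on which $\varphi$ vanishes nowhere.

By weak approximation, there are $g_1,\dots,g_m\in\GG(\wh F^\pp)g_\pp$ which meet every $H_{m_0}$-orbit in $Y$. Choose $\cc$ so that each $(K,g_j,\cc)$ is a CM datum. These choices do not involve $\pi$ or $\Omega$. For some $j$, the function $\sigma\mapsto\varphi(\sigma g_j)$ on $X$ is nonzero. So $P_{\Omega'}(g_j\varphi)\ne0$ for some character $\Omega'$ of $X$, and necessarily $\Omega'_\pp=\Omega_\pp$. Theorem \ref{formula} gives $L(1/2,\pi\times\Omega')\ne0$. The character $\chi=\Omega'/\Omega$ has the required properties.

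For the last assertion, it suffices to show that $Xg$ itself, with $\cc=\OO_F$, meets every $H_{m_0}$-orbit when the discriminant $D_K$ is large. This is Duke's equidistribution theorem on the fixed finite set $Y_{m_0}$, whose proof we recall. The functions on $Y_{m_0}$ are spanned by characters of $Z$ and by finitely many decomposable vectors $\varphi_0$ in transfers of cuspidal representations $\pi_0$. A nontrivial character of $Z$ has average zero on $Xg$ unless it is $\eta$, which excludes finitely many $K$. For $\varphi_0$, Theorem \ref{formula} and the Brauer-Siegel theorem give
\[ |P_{\mathbf 1}(g\varphi_0)|^2\ll|D_K|^{-1/2+o(1)}\,|L(1/2,\pi_0\otimes\eta)|. \]
This tends to zero by the subconvex bound $L(1/2,\pi_0\otimes\eta)\ll|D_K|^{1/2-\delta_0}$, with $\delta_0>0$, of \cite{MV2}.
\end{proof}

\subsection{The case of $k=1$}
Now $M=\widetilde H_1$. Let $J_n$ be the Jacobian of the compactified Shimura curve with complex points $Y_n$ away from the cusps. Put
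\[ \mathcal P=\varinjlim_n\Hom_F(J_n,A)\otimes_{\End(A)}\OO,\qquad M_A=\Hom_\OO(\mathcal P,\OO). \]
Evaluation gives a map $\varprojlim T_pJ_n\to\mathbf T_A\otimes_\OO M_A$, equivariant for $G$ and for the Galois group.

\begin{lemma}\label{MA}
The module $M_A$ is a Casimir module over $S=\ZZ_p$, with all $\chi_a=0$. The quotient $M_A/M_A^+$ is finite.
\end{lemma}

\begin{proof}
Suppose that $\varphi:J_n\to A$ induces the zero map $M\to A[p]$. By compactness it kills $J_m[p]$ for some $m\geq n$, so it is divisible by $p$ at level $m$. Thus $\mathcal P/p\mathcal P$ injects into $\Hom(M,\mathbf T_A/p\mathbf T_A)$. Dually, $M_A$ is a quotient of $(M\otimes\OO)^2$, on which $\TT$ acts through $\pi_A$. Since $\nu(\pi_A)\ne0$, Proposition \ref{casimir} gives the first assertion.

If $\KK$ is split, then $M_A/M_A^+$ is finitely generated over $\ZZ_p$. If it were infinite, there would be a nonzero $G^+$-invariant functional on $M$ with the Hecke eigenvalues of $\pi_A$. By \eqref{ss} it would be a class in $H^1(Y_0,\ov\QQ_p)$. This is impossible, since the component of $\pi_A$ at $\pp$ is irreducible and infinite-dimensional.
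\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{MA} and Theorem \ref{finite}, the module $\cN(M_A^+,\Lambda_T)$ has generators $c_1,\dots,c_r$ over $\Lambda_T$. Put $c_i(\varphi,\omega)=\operatorname{sp}_{\varphi,\omega}(c_i)$. Fix $e_0$ with $p^{e_0}M_A\subset M_A^+$.

Given a CM datum, let $z_0\in\mathfrak H^+$ be the fixed point of $K^\times$, and put $z(\sigma)=[z_0,\sigma g]\in Y$ for $\sigma\in X$. The map $z$ is $T$-equivariant. By Shimura's reciprocity law, $G_K=\operatorname{Gal}(\ov K/K)$ acts on these points by translation through a homomorphism $\rec:G_K\to X$. We let $G_K$ act on $Q$ and on $\OO[[X]]$ through $\rec$. The divisor $\nu z(\sigma)$ has degree zero on every component. Since $\nu$ kills the Hodge classes, the period of \cite{YZZ} is
\[ P_\Omega(g\varphi)=\nu(\pi_A)^{-1}\int_X\varphi(\nu z(\sigma))\otimes\Omega(\sigma)\,d\sigma. \]

For each open subgroup $H'\subset H$, consider the $1$-motive $\ZZ[X/(T\cap H')]\to J_{H'}$ given by $\sigma\mapsto\nu z(\sigma)$. The inverse limit of their Tate modules is an extension of $\ZZ_p[[X]]$ by $\varprojlim T_pJ_n$, with commuting actions of $G_K$ and $T$. Push it out along $p^{e_0}$ times the evaluation map, to obtain
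\[ 0\to\mathbf T_A\otimes_\OO M_A^+\to\mathcal E\to\ZZ_p[[X]]\to0. \]
Apply $\cN(-,Q)$. The sequence stays exact, because $Q$ is free over $\ZZ_p[[T_0]]$ and, in the split case, $t-1$ is surjective on the first term by Theorem \ref{finite} (ii). The element $\sum_{\sigma\in X/T_0}[\sigma]\otimes[\sigma]$ of the last term is fixed by $G_K$. Its coboundary is a class
\[ \kappa\in H^1\big(K,\mathbf T_A\otimes_\OO\cN(M_A^+,Q)\big). \]

To compute its specializations, choose $n$ such that $\varphi$ comes from $J_n$ and $\Omega$ is trivial on $T_n$. Map $y\otimes q$ to $\Omega(q)\int_{T_0}\Omega(h)\,y_nh\,dh$, where $y_n$ is the image of $y$ at level $n$. This defines a map of extensions, which sends our invariant element to $[X:T_0]\int_X[\sigma]\otimes\Omega(\sigma)\,d\sigma$. The coboundary map of a $1$-motive is the Kummer map. Composing with $\varphi$, we get
\begin{equation}\label{kummer}
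\operatorname{sp}_{\varphi,\Omega}(\kappa)=p^{e_0}\nu(\pi_A)[X:T_0]\cdot\operatorname{Kum}\big(P_\Omega(g\varphi)\big).
\end{equation}

By Theorem \ref{finite} (ii), the $c_i$ define a surjection $\OO[[X]]^r\to\cN(M_A^+,Q)$. It splits over the total ring of fractions, which is a product of fields. So there are a non-zero-divisor $\Delta_0$ and $\OO[[X]]$-linear forms $\psi_i$ on $\cN(M_A^+,Q)$ such that $\Delta_0y=\sum_i\psi_i(y)c_i$ for all $y$. These forms commute with $G_K$, which acts through $X$. Put
\[ \kappa_i=\psi_i(\kappa),\qquad\Delta=p^{e_0}\nu(\pi_A)[X:T_0]\Delta_0. \]
The theorem now follows from \eqref{kummer}.
\end{proof}

\end{document}
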